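\documentclass[hidelinks]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,lmodern,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\boxdot$}}{\end{proof}}

\newcommand{\rind}{r_{\mathrm{ind}}}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\bS}{\mathbf S}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}

\title{Induced Ramsey numbers with the Erd\H{o}s--Szekeres exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Erd\H{o}s and Szekeres showed that graphs $F$ and $H$ on $s\le t$ vertices have Ramsey number at most $\binom{s+t}{s}$. We prove that their induced Ramsey number is at most $\binom{s+t}{s}\exp(O(t^{0.98}))$. The classical bound therefore holds in the induced setting, with no loss in the exponential growth rate, for every ratio $t/s$. Earlier results gave a constant power of the binomial coefficient.
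\end{abstract}

\section{Introduction}

Throughout the paper, $F$ and $H$ are graphs on $s$ and $t$ vertices, where $s\le t$. The \emph{Ramsey number} $r(F,H)$ is the least $n$ such that every red/blue colouring of $E(K_n)$ has a blue $F$ or a red $H$. The argument of Erd\H{o}s and Szekeres~\cite{ES} gives
\begin{equation}\label{eq:ES}
 r(F,H)\le\binom{s+t}{s}.
\end{equation}
The \emph{induced Ramsey number} $\rind(F,H)$ is the least order of a graph $G$ such that every red/blue colouring of $E(G)$ has a blue $F$ or a red $H$ which is an induced subgraph of $G$. Its finiteness is a theorem of Deuber~\cite{Deuber}, Erd\H{o}s, Hajnal and P\'osa~\cite{EHP}, and R\"odl~\cite{Rodl}.

How much of \eqref{eq:ES} survives for induced copies? After work of Kohayakawa, Pr\"omel and R\"odl~\cite{KPR} and Conlon, Fox and Sudakov~\cite{CFS}, the first bound of the form $2^{O(t)}$ was found by Arag\~ao, Campos, Dahia, Filipe and Marciano~\cite{ACDFM}. Dragani\'c and Sudakov~\cite{DS} gave a short proof for pseudorandom hosts, and Axenovich~\cite{Ax} obtained $\rind(F,H)\le19^{s+t}$. Away from the diagonal, polynomial bounds for fixed $F$ were proved in~\cite{ACFK,ZKM}. Nenadov~\cite{Nen} then showed that
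\begin{equation}\label{eq:nenadov}
 \log\rind(F,H)\le Cs\log\frac{2t}{s}
\end{equation}
for an absolute constant $C$, and Yang~\cite{Yang} states the same bound with $C=10^8$. In other words, \eqref{eq:ES} holds for $\rind$ once its right-hand side is raised to a large constant power. We replace this power by a subexponential factor.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all graphs $F$ and $H$ on $s$ and $t$ vertices with $1\le s\le t$,
$$
 \rind(F,H)\le\binom{s+t}{s}\exp\bigl(Ct^{0.98}\bigr).
$$
\end{theorem}

Thus $\log\rind(F,H)\le(1+o(1))\log\binom{s+t}{s}$, uniformly for $t^{0.98}\le s\le t$. For every fixed ratio $y=t/s$ we get
$$
 \rind(F,H)\le\left(\frac{(1+y)^{1+y}}{y^y}+o(1)\right)^{s},
$$
and for $t^{0.98}\ll s\ll t$ we get $\rind(F,H)\le((e+o(1))t/s)^s$. The coefficient $1$ in front of $\log\binom{s+t}{s}$ cannot be replaced by a smaller absolute constant, because Brada\v{c}~\cite{Bradac} proved that $r(K_s,K_t)\ge(t/s)^{(1-o(1))s}$ when $s$ and $t/s$ tend to infinity. When $s$ is well below $t^{0.98}$, our error term dominates and we do not improve on \eqref{eq:nenadov}.

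A typical binomial random graph cannot serve as the host in Theorem~\ref{thm:main}, whatever its density. If $H$ has edge density $1/2$, such a graph needs $2^{(1/2-o(1))t}$ vertices merely to contain an induced copy of $H$. This exceeds our bound as soon as $t\ge10s$.

\paragraph{Proof overview.} We cut $V(F)$ and $V(H)$ into blocks of about $t^{0.1}$ vertices and run the Erd\H{o}s--Szekeres induction one block at a time. We can then afford to lose a polynomial factor in each step. Suppose that a blue copy of a block $B$ of $F$ has a large common blue neighbourhood $T$. By induction, $T$ contains the rest of $F$. However, a later vertex of $F$ should be joined only to a prescribed set $D\subseteq B$, whereas the vertices of $T$ are joined to the whole block.

The host is built to supply the missing non-edges cheaply. Copies of $B$ are indexed by vectors $\rho$, and the vertex which plays $a\in B$ knows all entries of $\rho$ except $\rho_a$. The entries indexed by $D$ form a \emph{key}, which is held by a random set of polynomially small density. A vertex is made non-adjacent to the holders of every key that it knows. The key for $D$ is known to all vertices playing $B\setminus D$, so its holders have all the required non-edges at once. It is known to none of the vertices playing $D$, and a discrepancy estimate shows that their common blue neighbourhood contains its fair share of holders. We use this to exchange a random sample of $T$ for a sample of suitable holders, while keeping many disjoint copies of the rest of $F$.

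The discrepancy estimate involves a union bound over the colours of the edges which meet the sample. For this to succeed, the sample must be much smaller than the supply of independent keys. We arrange this by sampling in clusters.

\paragraph{Comparison with previous work.} As in~\cite{Nen}, we alternate between joining large pieces and amplifying a robustness property, but both steps are carried out differently. Carrying a well-distributed family of copies through the induction is an idea from~\cite{ACDFM}. The keys follow the number-on-the-forehead model of Chandra, Furst and Lipton~\cite{CFL}, and cylinder intersections come from Babai, Nisan and Szegedy~\cite{BNS}. Lemma~\ref{lemma:linear} adapts a scheme of Gay, Kerenidis and Wee~\cite{GKW} for conditional disclosure of secrets. The exchange argument uses the minimax proof of the dense model theorem~\cite{Gowers,RTTV}, random approximation of test functions in the spirit of Conlon and Gowers~\cite{CG}, and a coupling of McDiarmid~\cite{McD}.

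\section{The host graph}

Put $k=s+t$. Since induced Ramsey numbers are finite, we may assume that $k$ is large. Logarithms are natural. We use the parameters
\begin{gather*}
 b=\lfloor k^{0.1}\rfloor,\qquad \delta=k^{-0.02},\qquad \theta=k^{-25},\qquad M=k^{12},\qquad
 \gamma=e^{-k^{0.21}},\qquad \eps=e^{-k^{0.22}},\\
 P=\lceil e^{k^{0.25}}\rceil,\qquad R=\lceil e^{k^{0.935}}\rceil,\qquad L_0=e^{k^{0.94}},\qquad L=e^{k^{0.97}},
\end{gather*}
and a prime field $\F$ with $e^{k^{0.42}}\le|\F|\le2e^{k^{0.42}}$. Let $N$ be the least power of two with $N\ge\binom ks e^{3k^{0.98}}$, and let $V=[N]$. By an \emph{interval} we mean a dyadic subinterval of $V$, singletons included. Note that $N\le e^k$ and that each vertex lies in at most $2k$ intervals.

Write $V(F)=[s]$ and $V(H)=[t]$. Cut each of $\{2,\dots,s\}$ and $\{2,\dots,t\}$ into \emph{blocks} of $b$ consecutive vertices, allowing the last block to be shorter. Blocks of $F$ are regarded as distinct from blocks of $H$. A \emph{trace} on a block $B$ is the set of neighbours in $B$ of an earlier vertex of the same graph. Each block has at most $k$ traces.

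One ingredient of the construction is a labelling under which edges look generic, while non-edges satisfy a rare relation.

\begin{lemma}\label{lemma:linear}
Let $\Gamma\in\{F,H\}$. There are uniformly distributed random vectors $\lambda_a\in\F^{\lceil5\sqrt k\rceil}$, for $a\in V(\Gamma)$, with the following properties. If $aa'$ is an edge, then $\lambda_a$ and $\lambda_{a'}$ are independent. If $aa'$ is a non-edge, then there are fixed nonzero linear forms $\psi_{aa'}$ and $\psi_{a'a}$ such that $\psi_{aa'}(\lambda_a)=\psi_{a'a}(\lambda_{a'})$ always holds.
\end{lemma}
\begin{proof}
Partition $V(\Gamma)$ into at most $\lceil\sqrt k\rceil$ parts of size at most $\lceil\sqrt k\rceil$. For each part $I$, take independent uniform vectors $y,y'\in\F^I\times\F^2$. A vertex $a\in I$ receives $y+ay'$ with the entry indexed by $a$ deleted. A vertex $a\notin I$ receives $(n_a\cdot y,\,n_a\cdot y')$, where $n_a=(\one_{N_\Gamma(a)\cap I},1,a)$. In addition, the two ends of each non-edge inside a part receive a common fresh uniform element of $\F$. Let $\lambda_a$ list everything that $a$ receives, padded with fresh uniform entries.

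Fix $I$, and consider what two vertices $a,a'$ receive from $y,y'$. If both lie in $I$, their data are independent and uniform because $y+ay'$ and $y+a'y'$ are. If neither does, the same holds because $n_a$ and $n_{a'}$ are linearly independent. Suppose that $a\in I$ and $a'\notin I$. If $aa'$ is an edge, the entries $y_a,y'_a$ make the data of $a'$ uniform given those of $a$. Otherwise $n_{a'}\cdot(y+ay')$ is a nonzero linear form in the data of either vertex.
\end{proof}

The host $G$ is defined from the following random choices, all of them independent.

\paragraph{Block channels.} For each interval $X$ and block $B$ there is a \emph{bundle} of $M$ \emph{channels} with \emph{domain} $X$. Let $\Omega_B=[P]^{B\cup\{0\}}$. For $\rho\in\Omega_B$ and $a\in B$, let $\rho_{-a}$ be $\rho$ with the entry $\rho_a$ deleted. In each channel of the bundle, each $v\in X$ gets a uniformly random \emph{label} of the form $(a,\rho_{-a})$. We call $a$ the \emph{role} of $v$ and $(a,\rho_0)$ its \emph{signature}. Two vertices are \emph{linked} if, in some block channel, they have different roles and the same $\rho_0$.

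A \emph{key} of such a channel $c$ is a triple $(c,D,\rho|_{D\cup\{0\}})$, where $D$ is a trace on $B$ and $\rho\in\Omega_B$. A vertex with label $(a,\rho_{-a})$ in $c$ \emph{knows} the keys $(c,D,\rho|_{D\cup\{0\}})$ with $a\notin D$. Every vertex of $V$ \emph{holds} every key with probability $\theta$. We say that $v$ \emph{repels} $u$ if $u$ holds a key known to $v$, and $u$ lies outside the domain of the channel of this key.

\paragraph{Linear channels.} For each $\Gamma\in\{F,H\}$ there is a bundle of $M$ channels with domain $V$. In each of them, every vertex gets a uniformly random label $(a,\lambda)\in V(\Gamma)\times\F^{\lceil5\sqrt k\rceil}$. Its role is $a$, and its signatures are the triples $(a,a',\psi_{aa'}(\lambda))$ for the non-edges $aa'$ of $\Gamma$. Two vertices \emph{clash} if, in some linear channel, they have labels $(a,\lambda)$ and $(a',\lambda')$ such that $aa'$ is a non-edge and $\psi_{aa'}(\lambda)=\psi_{a'a}(\lambda')$.

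\paragraph{Edges.} Declare each pair of vertices \emph{noisy} with probability $\theta$. A pair is a non-edge of $G$ if it is noisy, or its vertices clash, or its vertices are not linked and one of them repels the other. All remaining pairs are edges. An edge is \emph{ordinary} if its ends are not linked.

\medskip
A channel is \emph{frozen} on a set $U$ if some signature in this channel is common to all vertices of $U$. In that case $U$ lies in the domain and has a single role, so the channel causes no links, clashes or repulsions inside $U$. We call $U$ \emph{clean} if, in every channel which is not frozen on $U$, each signature belongs to at most $\theta|U|$ vertices of $U$. A label in a given channel is \emph{popular} in $U$ if it occurs on $U$ at least half as often as the average label does.

\begin{lemma}\label{lemma:host}
With probability $1-o(1)$, the following hold.
\begin{enumerate}[(i)]
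\item\label{h:frozen} On any set of at least $k$ vertices, at most $3k/\log P$ channels are frozen, and at most $3k/\log|\F|$ linear channels are frozen.
\item\label{h:popular} If $U$ lies in the domain of a bundle and $|U|\ge R$, then in some channel of the bundle all but a $2k^{-5}$-fraction of the labels are popular in $U$.
\item\label{h:noise} Between any two disjoint sets of size at least $k^{30}$, the density of noisy pairs lies in $[\theta/2,2\theta]$.
\item\label{h:clean} If $U$ is clean and $|U|\ge R$, then all but $k^{-8}|U|^2$ pairs in $U^2$ are ordinary edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Over all channels, there are at most $e^{2k}$ signatures and at most $e^{2k}$ keys. The probability that some $k$ vertices share signatures in $y$ channels is at most $e^{k^2+2ky}P^{-ky}$, which is $o(1)$ for $y>3k/\log P$. For linear channels we may replace $P$ by $|\F|$. This gives \eqref{h:frozen}.

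Suppose that \eqref{h:popular} fails for $U$ and a bundle with label set $\Sigma$. Then each channel has a set of labels which occurs on $U$ at least $k^{-5}|U|$ fewer times than expected. For fixed $U$ and fixed sets of labels, Hoeffding's inequality bounds the probability of this by $\exp(-2k^{-10}M|U|)=\exp(-2k^2|U|)$. There are at most $N^{|U|}2^{M|\Sigma|}$ choices of these sets, and $M|\Sigma|\le R$, so a union bound proves \eqref{h:popular}. Part \eqref{h:noise} follows from Chernoff's inequality and a union bound.

A binomial variable with mean $\mu$ exceeds $2\mu+y$ with probability at most $2^{-y}$. So we may also assume that, for all sets $U$ of vertices and $\mathcal K$ of keys, the number of pairs in $U\times\mathcal K$ in which the vertex holds the key is at most
\begin{equation}\label{eq:incidence}
 2\theta|U||\mathcal K|+k^2(|U|+|\mathcal K|).
\end{equation}
Let $U$ be clean and $n=|U|\ge R$, and ignore the frozen channels. Each vertex lies in the domains of at most $k^{15}$ channels. Hence it is linked to or clashes with at most $k^{16}\theta n$ vertices of $U$, and it knows at most $k^{16}$ keys. Each key is known to at most $k\theta n$ vertices of $U$. Apply \eqref{eq:incidence} to the set of keys known to at least $y$ vertices of $U$, and sum over $1\le y\le k\theta n$. This bounds the number of repulsions inside $U$ by $(2\theta n+k^2)k^{16}n+k^3\theta n^2$. Finally, averaging \eqref{h:noise} over balanced bipartitions of $U$ shows that at most $2\theta n^2$ ordered pairs are noisy. These estimates give \eqref{h:clean}.
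\end{proof}

\section{Finding copies of a block}

From now on, all copies are induced in $G$ and come with an embedding. A colouring of $G$ is \emph{avoiding} if it has no blue copy of $F$ and no red copy of $H$.

Let $c$ be a channel for a block $B$. A \emph{grid} for $c$ assigns an arbitrary vertex to each label. We write $v_a(\rho)$ for the vertex assigned to $(a,\rho_{-a})$, and stress that it does not depend on $\rho_a$. If $B$ is a block of $F$, we call $\rho\in\Omega_B$ \emph{good} when each $v_a(\rho)$ has label $(a,\rho_{-a})$ in $c$ and $a\mapsto v_a(\rho)$ is a blue copy of $F[B]$. For a block of $H$ we ask for a red copy of $H[B]$ instead. The next lemma finds grids with many good vectors, in either colour, inside every moderately large set.

\begin{lemma}\label{lemma:grid}
Suppose that $G$ satisfies Lemma~\ref{lemma:host} and has an avoiding colouring. Let $B$ be a block, let $X$ be an interval, and let $X'\subseteq X$ have size at least $L_0$. Then some channel for $X$ and $B$ has a grid in $X'$ for which at least $\gamma|\Omega_B|$ vectors are good.
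\end{lemma}
\begin{proof}
By symmetry, let $B$ be a block of $F$. Assuming that there is no such grid, we find a red copy of $H$.

\begin{claim}\label{claim:pair}
Every $Y\subseteq X'$ with $|Y|\ge R^2$ contains two disjoint sets of size at least $|Y|/R$ between which the red edges have density at least $1-k^{-4}$.
\end{claim}
\begin{claimproof}
Start with $Y'=Y$. As long as more than $P^{-2b}|Y'|$ vertices of $Y'$ share a signature in a linear channel which is not frozen on $Y'$, replace $Y'$ by the set of these vertices. Each replacement freezes a new linear channel. By Lemma~\ref{lemma:host}\eqref{h:frozen}, we stop with $|Y'|\ge e^{-7k^{0.93}}|Y|$. Each vertex of $Y'$ now clashes with at most $2MkP^{-2b}|Y'|$ others in $Y'$.

Apply Lemma~\ref{lemma:host}\eqref{h:popular} to $Y'$ and the bundle for $X$ and $B$. In the resulting channel, at least half of the vectors $\rho$ have all their labels $(a,\rho_{-a})$ popular. Fix such a $\rho$, and let $Y_a\subseteq Y'$ be the set of vertices with label $(a,\rho_{-a})$. Then $|Y_a|\ge|Y'|/(2bP^b)$.

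For $a\ne a'$, consider subsets of $Y_a$ and $Y_{a'}$ of relative size at least $\gamma$. Both have at least $|Y|/R$ vertices. All pairs between them are linked, and at most a $\theta$-fraction of these pairs clash. By Lemma~\ref{lemma:host}\eqref{h:noise}, the density of non-edges between them therefore lies in $[\theta/2,3\theta]$. If their blue density is less than $\theta$, we are done. So assume that blue edges and non-edges both have density at least $\theta/2$, for every such $\rho$ and every such pair of subsets.

Embed $F[B]$ greedily, placing $a$ in $Y_a$, and require each step to retain a $\theta/2$-fraction of each later candidate set. Each later set rules out fewer than $\gamma|Y_a|$ images for $a$, which leaves at least $((\theta/2)^b-b\gamma)|Y_a|$ choices. Hence a fraction at least $(\theta/4)^{b^2}\ge2\gamma$ of the tuples in $\prod_aY_a$ are blue copies of $F[B]$. Now assign to each label a uniformly random vertex of $Y'$ carrying it, independently, using any vertex of $Y'$ for an absent label. The expected number of good vectors is at least $\gamma|\Omega_B|$, contrary to our assumption.
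\end{claimproof}

We iterate the claim as Erd\H{o}s and Hajnal~\cite{EH} do. We assert that every $Y\subseteq X'$ with $|Y|\ge(2R)^hR^2$ contains a set $Z$ of size $2^hR^2$ such that all but a $(2^{-h}+4k^{-4})$-fraction of the pairs in $Z^2$ are red edges. This is trivial for $h=0$. For $h\ge1$, take $Y_1,Y_2$ from Claim~\ref{claim:pair}. At least half of the vertices of $Y_1$ are red to all but $2k^{-4}|Y_2|$ vertices of $Y_2$, and we find $Z_1$ among them by induction. Then at least half of the vertices of $Y_2$ are red to all but $4k^{-4}|Z_1|$ vertices of $Z_1$. We find $Z_2$ among these and put $Z=Z_1\cup Z_2$.

Taking $h=\lceil4\log_2k\rceil$ gives a set $Z$ with $|Z|\ge R^2$ in which at most $5k^{-4}|Z|^2$ ordered pairs fail to be red edges. Apply Lemma~\ref{lemma:host}\eqref{h:popular} to $Z$ and the linear bundle for $H$, and sample $(\lambda_a)$ from Lemma~\ref{lemma:linear}. With probability at least $1-2tk^{-5}$, all labels $(a,\lambda_a)$ are popular in the resulting channel. In that case, choose $u_a$ uniformly among the vertices of $Z$ with label $(a,\lambda_a)$.

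If $aa'$ is a non-edge of $H$, then $u_a$ and $u_{a'}$ clash. If $aa'$ is an edge, then $\lambda_a$ and $\lambda_{a'}$ are independent, so two given vertices with roles $a$ and $a'$ are both chosen with probability at most $(2t/|Z|)^2$. The expected number of edges of $H$ which are not mapped to red edges is thus at most $20t^2k^{-4}=o(1)$. So there is a red copy of $H$, a contradiction.
\end{proof}

\section{Amplifying richness}

Fix a colouring of $G$. For $i\in[s]$ and $j\in[t]$, an \emph{$(i,j)$-target} is a blue copy of $F[\{1,\dots,i\}]$ or a red copy of $H[\{1,\dots,j\}]$. Let $\nu_{i,j}(U)$ be the largest number of vertex-disjoint $(i,j)$-targets in $U$.

A \emph{$p$-selection} is a pair $(J,W)$ in which $J$ contains each vertex, and $W$ contains each interval, independently with probability $p$. Its \emph{sample} is $S_p=J\cap\bigcup W$. Our induction maintains the following property.

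\begin{definition}[Rich sets]
A set $U\subseteq V$ is \emph{$(p,\eta)$-rich} for $(i,j)$ if
$$
 \E\min\bigl\{\nu_{i,j}(U\cap S_p),\,p^2|U|\bigr\}\ge\eta p^2|U|.
$$
\end{definition}

Joining a block will decrease $\eta$. The lemma of this section restores it, at the price of a polynomial increase in $p$. The pair $(i,j)$ is fixed and omitted.

\begin{lemma}\label{lemma:amplify}
Let $0<\eta\le1$ and $0<p<\eta/k^2$, and let $p^2|U|\ge1$. If every $U'\subseteq U$ with $|U'|\ge|U|/2$ is $(p,\eta)$-rich, then $U$ is $(k^2p/\eta,\,k^{-6})$-rich.
\end{lemma}
\begin{proof}
Put $n=|U|$. A \emph{rule} chooses, for each outcome of a $p$-selection, a random family of at most $2p^2n$ disjoint targets in $U\cap S_p$. Given the selection, let $\mu$ be the expected size of the family and let $\ell_u$ be the probability that it covers $u$. We first find a rule with
\begin{equation}\label{eq:rule}
 \E\ell_u\le\eta p^2\quad\text{for all }u\in U,\qquad\text{and}\qquad \E\mu\ge\frac{\eta p^2n}{2k}.
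\end{equation}
Build a mixture of rules, starting with all weight on the rule which chooses nothing. Call $u$ saturated once $\E\ell_u=\eta p^2$. While the set $U'$ of unsaturated vertices has size at least $n/2$, its richness gives a rule inside $U'$ with $\E\mu\ge\eta p^2n/2$. Move weight from the empty rule to this one until a new vertex is saturated or the weight runs out. In the end, either the weight has run out or half of $U$ is saturated. Both cases give \eqref{eq:rule}, since targets have at most $k$ vertices.

Let $\sigma=\eta/k^2$ and $p_+=p/\sigma$. Generate the $p$-selection from a $p_+$-selection by retaining each selected vertex and interval with probability $\sigma$. A bar will denote conditional expectation given the $p_+$-selection. Corresponding indicators in the two selections have squared correlation at most $\sigma$. Expanding in the orthonormal product basis therefore gives
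\begin{equation}\label{eq:variance}
 \operatorname{Var}\bar\xi\le\sigma\operatorname{Var}\xi
\end{equation}
for every function $\xi$ of the $p$-selection. In particular, $\operatorname{Var}\bar\mu\le2\sigma p^2n\,\E\mu\le(4/k)(\E\mu)^2$.

For an interval $X\ni u$, let $\ell_{u,X}$ be the value of $\ell_u$ after forcing $u\in J$ and $X\in W$. Then $\E\ell_{u,X}\le\eta$, and \eqref{eq:variance} gives $\E\bar\ell_{u,X}^{\,2}\le\eta^2+\sigma\eta\le2\eta^2$. Moreover,
$$
 \ell_u\le\sum_{X\ni u}\one[u\in J,\ X\in W]\,\ell_{u,X}.
$$
There are at most $2k$ terms, and the conditional expectation of each has second moment at most $2\eta^2\sigma^4p_+^2$. Hence $\E\bar\ell_u^{\,2}\le8k^2\eta^2\sigma^2p^2$. By the inequalities of Chebyshev and Markov, with probability at least $1/2$ we have both
$$
 \bar\mu\ge\frac{\eta p^2n}{4k}\qquad\text{and}\qquad\sum_{u\in U}\bar\ell_u^{\,2}\le32k^2\eta^2\sigma^2p^2n.
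$$
Let $Q$ be the union of a largest family of disjoint targets in $U\cap S_{p_+}$. It meets every target in $U\cap S_p$, so $\bar\mu\le\sum_{u\in Q}\bar\ell_u$. On the event above, the Cauchy--Schwarz inequality gives $|Q|\ge p_+^2n/(512k^4)$. The family has at least $|Q|/k$ members, and the lemma follows.
\end{proof}

\section{Joining a block via cylinder intersections}

This section proves the inductive step.

\begin{lemma}\label{lemma:join}
With probability $1-o(1)$, the following holds for every avoiding colouring of $G$. Let $i$ and $j$ be the last vertices of blocks $B$ of $F$ and $B'$ of $H$, and put $x=i/(i+j)$. Let $L^{-4}\le p\le L^{-3}$ and $p'=\theta p/k$. Let $U$ be a clean set of size $n\ge L^{10}$, and suppose that
\begin{enumerate}[(a)]
\item every $T\subseteq U$ with $|T|\ge(xe^{-2\delta})^{|B|}n$ is $(p',k^{-6})$-rich for $(i-|B|,j)$;
\item every $T\subseteq U$ with $|T|\ge((1-x)e^{-2\delta})^{|B'|}n$ is $(p',k^{-6})$-rich for $(i,j-|B'|)$.
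\end{enumerate}
Then $U$ is $(2p,k^{-90})$-rich for $(i,j)$.
\end{lemma}

We begin with the discrepancy estimate. Fix a colouring, a pair $(i',j')$ and an integer $1\le m\le N$. For $\bS\subseteq V\times[k]$, say that a target with embedding $\iota$ \emph{fits} $\bS$ if $(\iota(a),a)\in\bS$ for each of its vertices $a$. Let $f(\bS)$ be the minimum of $m$ and the largest number of vertex-disjoint $(i',j')$-targets which fit $\bS$. A \emph{test} is a function of the form
$$
 \phi_{\bS,a}(u)=f\bigl(\bS\cup\{(u,a)\}\bigr)-f\bigl(\bS\setminus\{(u,a)\}\bigr)\in\{0,1\}.
$$
Put $w=\lceil\eps^{-2}\rceil$, and let $A\subseteq Z\subseteq V$. A subset of $Z$ is \emph{$A$-simple} if it can be obtained as follows. Add up $w$ tests $\phi_{\bS,a}$, each with $\bS\subseteq A\times[k]$, and take a union of level sets of the sum on $Z$. Then delete an interval, and delete all vertices linked to any of at most $b$ chosen vertices.

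\begin{lemma}\label{lemma:keys}
With probability $1-o(1)$, the following holds for every colouring and all $i',j',m$. Let $z$ and $g$ be integers with $L^3\le z\le N$ and $g\ge z/L^{1.1}$, and let $A\subseteq Z\subseteq V$ satisfy $|Z|\le z$ and $|A|\le z/L^2$. Let $D$ be a trace on a block $B$, and let $\mathcal C$ be a set of $g$ channels for $B$, each with a grid. For $c\in\mathcal C$ and $\rho\in\Omega_B$, let
\begin{itemize}
\item $E_{c,\rho}$ be any $A$-simple subset of $Z$;
\item $N_{c,\rho}$ be the common neighbourhood, in a fixed colour, of the vertices $v_a(\rho)$, $a\in D$, of the grid for $c$;
\item $K_{c,\rho}$ be the set of holders of the key $(c,D,\rho|_{D\cup\{0\}})$.
\end{itemize}
Then the average of $\theta|E_{c,\rho}\cap N_{c,\rho}|-|E_{c,\rho}\cap N_{c,\rho}\cap K_{c,\rho}|$ over $c$ and $\rho$ is at most $2\eps z$.
\end{lemma}
\begin{proof}
Condition on all labels, so that the links are known. Fix $z$ and $g$, and first regard $Z$, $\mathcal C$, $D$ and the sets $E_{c,\rho}$ as fixed. A \emph{cylinder intersection} is a set $\bigcap_{a\in D}I_a\subseteq\Omega_B$ in which membership of $I_a$ does not depend on $\rho_a$. Whatever the colouring and the grids are, $\{\rho:u\in N_{c,\rho}\}$ is a cylinder intersection. It thus suffices to bound the sum, over $c\in\mathcal C$ and $u\in Z$, of
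$$
 \xi_{c,u}=\max_I\frac1{|\Omega_B|}\sum_{\rho\in I}\one[u\in E_{c,\rho}]\bigl(\theta-\one[u\in K_{c,\rho}]\bigr),
$$
where $I$ ranges over cylinder intersections. These variables are independent and lie in $[\theta-1,\theta]$.

If $D=\varnothing$, then $I=\Omega_B$ and $\E\xi_{c,u}=0$. Otherwise, fix the entries of $\rho$ outside $D$. The remaining $P^{|D|}$ vectors give distinct keys, and cylinder intersections have at most $2^{|D|P^{|D|-1}}$ restrictions to this set of vectors. The usual bound for the expected maximum of subgaussian variables, averaged over the fixed entries, gives $\E\xi_{c,u}\le\sqrt{b/P}\le\eps$. By Hoeffding's inequality,
$$
 \Pr\Bigl[\sum_{c,u}\xi_{c,u}>2\eps gz\Bigr]\le\exp(-2\eps^2gz).
$$

It remains to count the choices that we fixed. Specifying $Z,A,\mathcal C,D,i',j',m$ takes $O(kz+kg)$ bits. Recording, for each pair in $Z$ which meets $A$, whether it is red, blue or a non-edge takes $O(z^2/L^2)$ bits. This record determines on $Z$ every test with $\bS\subseteq A\times[k]$. Each $A$-simple set then takes a further $O(wk^2z/L^2)$ bits. The total is
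$$
 O\bigl(kz+kg+z^2/L^2+gP^{b+1}wk^2z/L^2\bigr)=o(\eps^2gz).
$$
A union bound over these choices, and over $z$ and $g$, completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:join}]
Assume that $G$ satisfies Lemmas~\ref{lemma:host} and~\ref{lemma:keys}, and suppose that $U$ is not $(2p,k^{-90})$-rich for $(i,j)$.

\paragraph{A small cover.} Take independent $p$-selections $(J,W)$ and $(J',W')$, with samples $S$ and $S'$. Their union can be coupled inside $S_{2p}$. Let $\mathcal B$ be the event that $\nu_{i,j}(U\cap(S\cup S'))\ge4p^2n$. On $\mathcal B$, put $Q=\varnothing$. Otherwise, let $Q$ be the union of a largest family of disjoint $(i,j)$-targets in $U\cap(S\cup S')$, so that $Q$ meets every such target. By our supposition, $\Pr[\mathcal B]\le k^{-90}$ and $\E|Q|\le4k^{-89}p^2n$.

Let $U_1$ consist of the vertices of $U$ which have ordinary edges to all but $k^{-4}n$ vertices of $U$. By Lemma~\ref{lemma:host}\eqref{h:clean}, $|U\setminus U_1|\le k^{-4}n$. Call an interval large if it contains at least $L/p$ vertices of $U_1$, and let $\cX_0$ be the family of minimal large intervals. These are disjoint, and each contains fewer than $2L/p$ vertices of $U_1$. There are at most $2k|\cX_0|$ large intervals, and every vertex lies in a half of a large interval which is not itself large. Hence $|U_1|\le4k|\cX_0|L/p$, and so $|\cX_0|\ge pn/(5kL)$.

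By the inequalities of Markov and Chernoff, we can fix $J'$ so that each $X\in\cX_0$ contains at least $L/2$ vertices of $J'\cap U_1$ and, conditionally on $J'$,
\begin{equation}\label{eq:cover}
 \Pr[\mathcal B]\le3k^{-90}\qquad\text{and}\qquad\E|Q|\le12k^{-89}p^2n.
\end{equation}
We keep this $J'$ for the rest of the proof. The set
$$
 U_0=\{u\in U:\Pr[u\in Q]\le k^{-80}p^2\}
$$
misses at most $12k^{-9}n$ vertices of $U$. For $X\in\cX_0$, call $v\in X\cap J'\cap U_1$ \emph{reliable} if $\Pr[v\in Q\mid X\in W']\le k^{-80}$. By \eqref{eq:cover}, at most $12k^{-9}pn$ of these vertices, over all $X$, are unreliable. So at least half of the intervals in $\cX_0$ contain at least $L/4$ reliable vertices.

\paragraph{The Erd\H{o}s--Szekeres step.} A reliable $v\in X$ has at least $e^{-\delta}n$ ordinary edges to $U_0\setminus X$. Either $xe^{-\delta}n$ of them are blue or $(1-x)e^{-\delta}n$ of them are red. The rest of the argument is symmetric in the colours. We may therefore assume that there is a family $\cX\subseteq\cX_0$ of size $g\ge pn/(20kL)$, each member of which contains at least $L/8$ reliable vertices of the first kind.

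Fix $X\in\cX$. For the moment, neighbourhoods refer to ordinary blue edges into $U_0\setminus X$. We apply dependent random choice (see~\cite{FS}). Put
$$
 y=xe^{-\delta}\ge\frac1{2k},\qquad l=\lceil\delta^{-1}\log(3L_0)\rceil,\qquad n'=\lceil(xe^{-2\delta})^{|B|}n\rceil.
$$
Take $\lceil2L_0y^{-l}\rceil\le L/8$ of the vertices just found, and keep those whose neighbourhoods contain $l$ independent uniform vertices of $U$. In expectation, at least $2L_0$ vertices are kept. The expected number of kept $|B|$-sets with fewer than $n'$ common neighbours is at most $(3L_0e^{-\delta l})^{|B|}\le1$. Deleting a vertex from each such set, we obtain a set $X'\subseteq X$ of at least $L_0$ reliable vertices, any $|B|$ of which have at least $n'$ common neighbours.

Lemma~\ref{lemma:grid} gives a channel $c=c(X)$ and a grid in $X'$ with at least $\gamma|\Omega_B|$ good vectors. For each good $\rho$, fix a set $T=T(X,\rho)\subseteq U_0\setminus X$ of exactly $n'$ common neighbours of the vertices $v_a(\rho)$, $a\in B$. By (a), it is $(p',k^{-6})$-rich for $(i',j)$, where $i'=i-|B|$.

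Define $f$ and the tests using $(i',j)$ and $m=\lceil(p')^2n'\rceil$, and put $z=\lceil k^9pn\rceil$. Since $p=k^{26}p'$ and $n\le(2k)^bn'$, our parameters satisfy
\begin{equation}\label{eq:parameters}
 m\le2(p')^2n',\qquad pz\le m/\gamma,\qquad L^3\le z\le N,\qquad g\ge z/L^{1.1},\qquad pg\ge\eps^{-2}.
\end{equation}

\paragraph{Substitutes for the common neighbourhood.} Given $W$, put
$$
 q(u)=\Pr[u\in Q\mid W,\ u\in J]\qquad\text{and}\qquad Z=\Bigl\{u\in U\cap\bigcup W:q(u)\le k^{-40}\Bigr\}.
$$
Markov's inequality gives
\begin{equation}\label{eq:Z}
 \Pr[|Z|>z]\le2k^{-8},\qquad\text{and}\qquad\Pr[q(u)>k^{-40}]\le k^{-40}p\quad\text{for }u\in U_0.
\end{equation}

Let $X\in\cX$ and let $\rho$ be good. Let $O$ consist of $X$ and all vertices linked to some $v_{a}(\rho)$, $a\in B$. Note that $T\cap O=\varnothing$. For $a\le i'$, define
$$
 Y_a=(Z\cap N_{c,\rho}\cap K_{c,\rho})\setminus O,
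$$
using the notation of Lemma~\ref{lemma:keys} with the colour blue and the trace $D=N_F(a)\cap B$. A vertex of $Y_a$ is joined in blue to $v_{a'}(\rho)$ for $a'\in D$. For $a'\in B\setminus D$, it is repelled by $v_{a'}(\rho)$ and not linked to it, so the two are non-adjacent. Thus it attaches to our copy of $F[B]$ exactly as $a$ should. For $i'<a\le k$, put $Y_a=Z$.

Let $\Phi$ be the set of functions on $Z$ of the form $\E\phi_{\bS,a}$, where the random pair $(\bS,a)$ can be coupled with a $p$-random set $J_0\subseteq Z$ so that $\bS\subseteq J_0\times[k]$. This set is compact and convex. Let $\mathcal H_a$ be the set of functions $h$ on $Z$ with $0\le h\le\one_{Y_a}$ and $\sum_uh(u)\le\theta|T\cap Z|$. Define
$$
 \Delta_a(X,\rho)=\min_{h\in\mathcal H_a}\ \max_{\phi\in\Phi}\ \sum_{u\in Z}\bigl(\theta\one_T(u)-h(u)\bigr)\phi(u),
$$
and let $h_a$ attain the minimum. From now on, $X$ is uniform in $\cX$ and $\rho$ is uniform among its good vectors, independently of the selections.

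\begin{claim}\label{claim:model}
For every $W$ with $|Z|\le z$ and every $a\in[k]$, we have $\E_{X,\rho}\,\Delta_a(X,\rho)\le4\eps z/\gamma$.
\end{claim}
\begin{claimproof}
For $a>i'$, take $h=\theta\one_{T\cap Z}$. Let $a\le i'$. By the minimax theorem, for each $X$ and each good $\rho$ there is $\phi\in\Phi$ such that
\begin{equation}\label{eq:dual}
 \Delta_a(X,\rho)\le\sum_{u\in Z}\bigl(\theta\one_T(u)-h(u)\bigr)\phi(u)\qquad\text{for all }h\in\mathcal H_a.
\end{equation}
Take independent $p$-random sets $J_1,\dots,J_w\subseteq Z$, the same for all $X$ and $\rho$, and let $A$ be their union. Then $\Pr[|A|>z/L^2]\le wpL^2\le\eps$. For each $(X,\rho)$, use the coupling in the definition of $\Phi$ to draw from each of $J_1,\dots,J_w$ a test with mean $\phi$. These $w$ tests are independent, so their average $\tilde\phi$ satisfies $\E\|\phi-\tilde\phi\|_1\le z/\sqrt w\le\eps z$.

Let $E$ be the union of those level sets $I\subseteq Z$ of $\tilde\phi$ for which $\theta|T\cap I|>|Y_a\cap I|$. There is an $h\in\mathcal H_a$ whose sum over each level set $I$ is $\min\{\theta|T\cap I|,|Y_a\cap I|\}$. Substituting it in \eqref{eq:dual} gives
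$$
 \max\{\Delta_a(X,\rho),0\}\le\|\phi-\tilde\phi\|_1+\theta|T\cap E|-|Y_a\cap E|.
$$
The set $E_{c,\rho}=E\setminus O$ is $A$-simple. Moreover, $T\cap E\subseteq E_{c,\rho}\cap N_{c,\rho}$ and $Y_a\cap E=E_{c,\rho}\cap N_{c,\rho}\cap K_{c,\rho}$.

For vectors which are not good, put $E_{c,\rho}=\varnothing$ and $\Delta_a=0$. Apply Lemma~\ref{lemma:keys} when $|A|\le z/L^2$, use $\Delta_a\le z$ otherwise, and take expectations. This shows that the average of $\max\{\Delta_a,0\}$ over $\cX\times\Omega_B$ is at most $4\eps z$. Restricting to good vectors costs a factor of at most $1/\gamma$.
\end{claimproof}

\paragraph{The exchange.} Given $X$, $\rho$ and $W$, form random sets $\bS^0,\bS^1\subseteq Z\times[k]$. In each of them the pairs appear independently, with
$$
 \Pr[(u,a)\in\bS^0]=\frac pk\,\theta\one_T(u)=p'\one_T(u)\qquad\text{and}\qquad\Pr[(u,a)\in\bS^1]=\frac pk\,h_a(u).
$$
We show that $\E f(\bS^0)$ is large, that $\E f(\bS^1)$ is almost as large, and that $Q$ forces $\E f(\bS^1)$ to be small.

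The set $T$ is rich and independent of $W$, and $p\ge p'$. So a $p'$-random subset $T'$ of $T\cap\bigcup W$ satisfies $\E f(T'\times[k])\ge k^{-6}m/2$. By \eqref{eq:Z}, restricting $T'$ to $Z$ loses at most $k^{-40}pp'n'\le k^{-14}m$ in expectation. Next, one vertex $u\in T\cap Z$ at a time, replace the single coin which includes all pairs $(u,a)$ by $k$ independent coins. Since $u$ can be used only once, given the other vertices there is a set $I\subseteq[k]$ such that $u$ adds one to $f$ if some $(u,a)$ with $a\in I$ is present, and adds nothing otherwise. The replacement does not decrease the probability of this event. Therefore
\begin{equation}\label{eq:ideal}
 \E f(\bS^0)\ge k^{-6}m/3.
\end{equation}

Now move the inclusion probabilities linearly from those of $\bS^0$ to those of $\bS^1$, and let $\bS^\tau$ be the random set at time $\tau\in[0,1]$. Vertices occur in $\bS^\tau$ independently and with probability at most $p$, so $\E\phi_{\bS^\tau,a}\in\Phi$. For fixed $X$, $\rho$ and $W$, it follows that
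$$
 -\frac{d}{d\tau}\E f(\bS^\tau)=\frac pk\sum_{a=1}^k\sum_{u\in Z}\bigl(\theta\one_T(u)-h_a(u)\bigr)\E\phi_{\bS^\tau,a}(u)\le\frac pk\sum_{a=1}^k\Delta_a(X,\rho).
$$
Integrate and average, using $0\le f\le m$ when $|Z|>z$. Claim~\ref{claim:model} and \eqref{eq:parameters}, \eqref{eq:Z} and \eqref{eq:ideal} give
\begin{equation}\label{eq:real}
 \E\bigl[f(\bS^1)\one[|Z|\le z]\bigr]\ge k^{-6}m/3-2k^{-8}m-4\eps pz/\gamma\ge k^{-6}m/4.
\end{equation}

For the upper bound, condition on $X\in W'$. This does not affect the left-hand side of \eqref{eq:real}, because $W'$ was not used to sample $\bS^1$. To measure its effect on $Q$, note that the variables $(\one[X\in W']-p)/\sqrt{p(1-p)}$, $X\in\cX$, are orthonormal. By Bessel's inequality, every event $\mathcal E$ satisfies
\begin{equation}\label{eq:bessel}
 \frac1g\sum_{X\in\cX}\bigl|\Pr[\mathcal E\mid X\in W']-\Pr[\mathcal E]\bigr|\le(pg)^{-1/2}\le\eps.
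\end{equation}
This remains true after conditioning on $W$ and on $u\in J$.

Let $S^1$ be the set of vertices which occur in $\bS^1$. Each vertex occurs with probability at most $p$, so we can generate $\bS^1$ from $J$ by further independent choices in such a way that $S^1\subseteq J\cap Z\subseteq S$. Since $X\in W'$, our copy of $F[B]$ lies in $S'$. Its vertices are reliable. By \eqref{eq:cover} and \eqref{eq:bessel}, the probability that it meets $Q$ or that $\mathcal B$ occurs is at most $bk^{-80}+3k^{-90}+\eps\le k^{-79}$.

Suppose that neither happens. A red $(i',j)$-target which fits $\bS^1$ is already an $(i,j)$-target in $U\cap S$. A blue one forms an $(i,j)$-target together with our copy of $F[B]$, by the definition of the sets $Y_a$. In both cases it must meet $Q$, and so $f(\bS^1)\le|S^1\cap Q|$. Given $X$, $\rho$ and $W$, we have
$$
 \E|S^1\cap Q|\le\frac pk\sum_{a=1}^k\sum_{u\in Z}h_a(u)\Pr[u\in Q\mid W,\ u\in J,\ X\in W'].
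$$
By \eqref{eq:bessel}, replacing the last probability by $q(u)\le k^{-40}$ changes the average over $X$ and $\rho$ by at most $\eps p|Z|$. Also $\sum_uh_a(u)\le\theta|T\cap Z|$ and $\E|T\cap Z|\le2kpn'$. Altogether,
$$
 \E\bigl[f(\bS^1)\one[|Z|\le z]\bigr]\le k^{-79}m+2k^{-39}\theta p^2n'+\eps pz\le k^{-11}m.
$$
This contradicts \eqref{eq:real}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Lemma~\ref{lemma:join} applies only to clean sets. Passing to a clean subset may be expensive in a single step, but it freezes channels, and few channels can ever be frozen. To keep track of this, let $\operatorname{fr}(U)$ be the number of channels frozen on $U$, and define the weight
$$
 \|U\|=|U|\,\theta^{-\min\{\operatorname{fr}(U),\,k^{0.8}\}}.
$$
Then $|U|\le\|U\|\le L|U|$, and $\|T\|/|T|\ge\|U\|/|U|$ whenever $\varnothing\ne T\subseteq U$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
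Fix a graph $G$ satisfying Lemmas~\ref{lemma:host} and~\ref{lemma:join}, and suppose that it has an avoiding colouring.

We first observe that every $U$ with $\|U\|\ge L^{11}$ has a clean subset of weight at least $\|U\|$. Indeed, take a subset of maximum weight. It has at least $L^{10}$ vertices, so at most $3k^{0.75}$ channels are frozen on it, by Lemma~\ref{lemma:host}\eqref{h:frozen}. If it were not clean, more than a $\theta$-fraction of it would have a further frozen channel, and hence a larger weight.

Consider the pairs $(i,j)$ in which each entry is either $1$ or the last vertex of a block of the corresponding graph. Let $d=d(i,j)$ be the number of blocks of $F$ inside $[i]$ plus the number of blocks of $H$ inside $[j]$, and put
$$
 p_d=(4k^{118})^dL^{-4}\qquad\text{and}\qquad n_{i,j}=4^dL^{11}e^{2\delta(i+j)}\binom{i+j}{i}.
$$
Since $d\le k/b+2$, we have $p_d\le L^{-3}$. We prove by induction on $d$ that every $U$ with $\|U\|\ge n_{i,j}$ is $(p_d,k^{-6})$-rich for $(i,j)$.

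If $i=1$ or $j=1$, then every vertex is a target. The singleton intervals alone put each vertex in $S_{p_d}$ independently with probability $p_d^2$. As $p_d^2|U|\ge L^2$, the assertion follows from Chernoff's inequality.

Otherwise, let $B$, $B'$ and $x$ be as in Lemma~\ref{lemma:join}, and put $p=k^{26}p_{d-1}$. We have
$$
 \binom{i+j-|B|}{j}\le x^{|B|}\binom{i+j}{i}\qquad\text{and}\qquad\binom{i+j-|B'|}{i}\le(1-x)^{|B'|}\binom{i+j}{i}.
$$
By the induction hypothesis, every clean set of weight at least $n_{i,j}/4$ therefore satisfies the assumptions of Lemma~\ref{lemma:join}, and so is $(2p,k^{-90})$-rich for $(i,j)$.

Let $U'\subseteq U$ have size at least $|U|/2$. As long as at least $|U|/4$ vertices of $U'$ remain, we can remove from them a clean set of weight at least $n_{i,j}/4$. The removed sets are disjoint and cover at least half of $U'$. The expectation in the definition of richness is superadditive over disjoint sets, so $U'$ is $(2p,k^{-90}/2)$-rich. Lemma~\ref{lemma:amplify} now shows that $U$ is $(4k^{92}p,k^{-6})$-rich. Since $4k^{92}p=p_d$, this completes the induction.

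Finally, $n_{s,t}\le\binom ks e^{3k^{0.98}}\le N$. So $V$ is rich for $(s,t)$, and in particular it contains an $(s,t)$-target. This contradicts the choice of the colouring. Hence
$$
 \rind(F,H)\le N\le2\binom{s+t}{s}\exp\bigl(3(s+t)^{0.98}\bigr)
$$
for all sufficiently large $s+t$, which proves the theorem.
\end{proof}

\end{document}
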